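# The round sphere minimizes every partial sum of reciprocal eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $n$, the round metric is the unique minimizer of $\lambda_1^{-1}+\dots+\lambda_n^{-1}$ among metrics of given area on $S^2$. Conical singularities, and more general measures, are allowed. The case $n\le 3$ is Hersch's theorem of 1970. The proof rests on the observation that these sums are convex along Mabuchi geodesics. We go on to show that the round sphere uniquely minimizes the spectral zeta function at every $s>0$ and, at area $4\pi$, the heat trace at every time $t\ge 5/4$.

## 1. Introduction

Spreafico and Zerbini [SZ] computed the spectrum and the zeta invariants of the deformed spheres $S^2_k$, which carry the conical metrics $d\theta^2+k^2\sin^2\theta\,d\phi^2$. Their motivation was to see how these invariants respond when the round symmetry is broken. We study that question for arbitrary deformations.

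Normalize the area to be $4\pi$. Let $0<\lambda_1\le\lambda_2\le\cdots$ be the nonzero Laplace eigenvalues, and put
$$\zeta(s)=\sum_k\lambda_k^{-s},\qquad Z(t)=1+\sum_k e^{-t\lambda_k}.$$
The round eigenvalues $\lambda_k^0$ are the numbers $\Lambda_l=l(l+1)$, with multiplicity $2l+1$. Set $S_n=\sum_{k\le n}1/\lambda_k^0$.

### Previous results

* Hersch [H] proved $\lambda_1^{-1}+\lambda_2^{-1}+\lambda_3^{-1}\ge 3/2$. For recent refinements and analogues, see Eddaoudi [E] and Wang–Zeng [WZ1, WZ2].
* Karpukhin, Nadirashvili, Penskoi and Polterovich [KNPP] proved the sharp individual bounds $\lambda_k\le 2k$. Summing them gives asymptotically only half of $S_n\sim\log n$.
* Among smooth metrics, the round one maximizes the determinant (Onofri [O], Osgood–Phillips–Sarnak [OPS]). It also minimizes the finite part of $\zeta$ at $s=1$; Morpurgo [M1] identified this with the logarithmic Hardy–Littlewood–Sobolev inequality.
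* Morpurgo [M2] proved local minimality of the heat trace at the round metric. Fischetti, Wallis and Wiseman [FWW] gave numerical evidence that the minimum is global. Morpurgo [M3] also obtained sharp trace inequalities for conformally invariant operators by rearrangement.

To our knowledge, the sharp lower bound for $\sum_{k\le n}\lambda_k^{-1}$ on $S^2$ was not known for any $n\ge4$, nor that for $\zeta(s)$ on the range $s>1$.

### Results

Let $g_0$ be the unit round metric, $\sigma$ its area measure divided by $4\pi$, and $\Delta=-\operatorname{div}\nabla$ its Laplacian. Put $D(f)=\int|\nabla f|^2d\sigma$.

A probability measure $\mu$ on $S^2$ is *admissible* if the identity on $C^\infty$ extends to a compact map $H^1(S^2)\to L^2(\mu)$; see [GKL]. Its eigenvalues $\lambda_k(\mu)$ are those of the Rayleigh quotient $D(f)/\int f^2d\mu$. We call $\mu$ *round* if it is a Möbius image of $\sigma$.

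Every probability measure $\rho\sigma$ with $\rho\in L^p$, $p>1$, is admissible. By uniformization, every smooth or conical metric of area $4\pi$ is isometric to $\rho g_0$ for such a $\rho$. The eigenvalues of its Friedrichs Laplacian are then $\lambda_k(\rho\sigma)$.

**Theorem 1.** *For every admissible $\mu$ and every $n\ge1$,*
$$\sum_{k=1}^n\frac1{\lambda_k(\mu)}\ \ge\ \sum_{k=1}^n\frac1{\lambda_k^0}.$$
*Equality for a single $n$ holds if and only if $\mu$ is round.*

The mechanism is the following convexity theorem. Mabuchi geodesics are recalled in Section 3.

**Theorem 2.** *For every $n$, the sum $\sum_{k\le n}\lambda_k^{-1}$ is convex along the weak Mabuchi geodesic joining any two smooth positive probability measures on $S^2$.*

Theorem 1 controls all convex spectral functionals at once.

**Corollary 3.** *Let $\mu$ be admissible.*

*(a) If $\Phi:[0,\infty)\to[0,\infty)$ is convex and $\Phi(0)=0$, then $\sum_{k\le n}\Phi(1/\lambda_k(\mu))\ge\sum_{k\le n}\Phi(1/\lambda^0_k)$ for $1\le n\le\infty$.*

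*(b) If $\mu$ is not round, then $\zeta_\mu(s)>\zeta_\sigma(s)$ for every $s>1$.*

*(c) If $\mu$ is not round, then $Z_\mu(t)>Z_\sigma(t)$ for every $t\ge5/4$.*

To pass the pole of $\zeta$, assume that $\mu=\rho\sigma$ with $\rho\in L^p$, $p>1$, and that
$$Z_\mu(t)-Z_\sigma(t)=O(t^{-\delta})\quad\text{as }t\to0,\text{ for every }\delta>0. \tag{1}$$
This holds for smooth metrics and for the deformed spheres rescaled to area $4\pi$. Then
$$\eta(s):=\zeta_\mu(s)-\zeta_\sigma(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}(Z_\mu-Z_\sigma)\,dt$$
is holomorphic for $\operatorname{Re}s>0$. For $m>0$ set
$$R(m)=\int_0^\infty(1-e^{-mt})(Z_\mu-Z_\sigma)\,\frac{dt}t .$$
Whenever the zeta determinants of $g=\rho g_0$ are defined, the Mellin transform gives
$$R(m)=\log\frac{\det(\Delta_g+m)}{\det'\Delta_g}-\log\frac{\det(\Delta+m)}{\det'\Delta}.$$

**Theorem 4.** *Under these assumptions, if $\mu$ is not round, then*
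$$\zeta_\mu(s)-\zeta_\sigma(s)>0\quad\text{for every }s>0,$$
*and $0\le R(m)<m\,\eta(1)$ for every $m>0$.*

For the deformed spheres this gives $k^{-s}\zeta(s,\Delta_{S^2_k})-\zeta(s,\Delta_{S^2_1})>0$ for all $s>0$ and $k\ne1$. For smooth metrics, letting $m\to\infty$ in $R(m)\ge0$ recovers the determinant inequality of [O, OPS].

The main new content is Theorems 1 and 2. The additional step needed for $0<s<1$ adapts the rearrangement method of Luttinger [L] and Morpurgo [M3]. We do not settle the heat trace inequality for $t<5/4$.

## 2. Preliminaries

Let $H_l$ be the space of spherical harmonics of degree $l$, with $L^2(\sigma)$-orthonormal basis $Y_{lj}$. Recall that $\sum_jY_{lj}^2=2l+1$. Let $\mathcal H=\{f\in H^1:\int f\,d\sigma=0\}$, with inner product $D$.

For any probability measure $\mu$, put $\operatorname{Var}_\mu f=\int f^2d\mu-(\int f\,d\mu)^2$ and
$$J_n(\mu)=\sup\sum_{k=1}^n\operatorname{Var}_\mu u_k,\qquad E(\mu)=\sum_{l\ge1}\sum_j\frac1{\Lambda_l}\Big(\int Y_{lj}\,d\mu\Big)^2. \tag{2}$$
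The supremum is over smooth $D$-orthonormal families $u_1,\dots,u_n$. Both functionals are weakly lower semicontinuous, and $J_n$ is Möbius invariant. For a Dirac mass, $E=\infty$.

Suppose $\mu$ is admissible. The forms $\int f^2d\mu$ and $\operatorname{Var}_\mu f$ define compact nonnegative operators $\tilde C_\mu$ and $C_\mu$ on $\mathcal H$. Write $\mu=(1-\Delta\varphi)\sigma$ with $\varphi\in\mathcal H$. Then
$$\tilde C_\mu=C_\mu+\varphi\otimes\varphi,\qquad E(\mu)=D(\varphi)<\infty. \tag{3}$$
The nonzero eigenvalues of $C_\mu$ are the numbers $1/\lambda_k(\mu)$. By Ky Fan's principle, $J_n(\mu)=\sum_{k\le n}1/\lambda_k(\mu)$.

The smooth positive measure $\mu^\tau=e^{-\tau\Delta}\mu$ is an average of rotated copies of $\mu$, and the rotations concentrate at the identity as $\tau\to0$. Rotations act unitarily and strongly continuously on $\mathcal H$, and $\tilde C_\mu$ is compact. Hence $C_{\mu^\tau}\to C_\mu$ in norm, and
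$$J_n(\mu^\tau)\to J_n(\mu),\qquad E(\mu^\tau)\le E(\mu). \tag{4}$$

We also need the dual variational principle. Let $G(x,y)=-\log|x-y|^2$, with the distance taken in $\mathbb R^3$. If $h$ has $\sigma$-mean zero, then $u=\int G(\cdot,y)h(y)\,d\sigma(y)$ solves $\Delta u=h$. So for smooth positive $\mu$, Ky Fan's principle gives
$$J_n(\mu)=\max\sum_{k=1}^n\iint G(x,y)f_k(x)f_k(y)\,d\mu(x)\,d\mu(y). \tag{5}$$
Here the $f_k$ are orthonormal in $L^2(\mu)$ and have $\mu$-mean zero. The maximum is attained at the first $n$ nonconstant eigenfunctions.

## 3. Convexity

We use the viewpoint of Semmes and Donaldson [D] that Mabuchi geodesics are Hamiltonian flows in imaginary time. A real Hamiltonian flow preserves $\mu$, so it cannot increase the sum in (5) beyond its maximum. Since $\log|z-z'|$ is pluriharmonic, the second variation in imaginary time has the opposite sign. We now make this precise.

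Let $\varphi_t$ be a smooth family of functions, defined near $t=0$, with $\rho_t=1-\Delta\varphi_t>0$. Put
$$\mu_t=\rho_t\sigma,\qquad v_t=-\frac{\nabla\dot\varphi_t}{\rho_t},\qquad c=\ddot\varphi_0-\frac{|\nabla\dot\varphi_0|^2}{\rho_0}.$$
Since $\dot\rho_t+\operatorname{div}(\rho_tv_t)=0$, the flow $\alpha_t$ of $v_t$ pushes $\mu_0$ to $\mu_t$.

Let $w$ be the field $v=v_0$ rotated by $90^\circ$. Then $\operatorname{div}(\rho_0w)=0$, so the flow $\beta_\theta$ of $w$ preserves $\mu_0$. Thus $F=F_{t,\theta}=\alpha_t\circ\beta_\theta$ pushes $\mu_0$ to $\mu_t$.

Let $f_1,\dots,f_n$ be $L^2(\mu_0)$-orthonormal eigenfunctions for $\lambda_k=\lambda_k(\mu_0)$. Define
$$j(t,\theta)=\sum_{k=1}^n\iint G(Fx,Fy)f_k(x)f_k(y)\,d\mu_0(x)\,d\mu_0(y).$$
The functions $f_k\circ F^{-1}$ are competitors in (5) for $\mu_t$. Therefore
$$j(t,\theta)\le J_n(\mu_t),\qquad j(0,0)=J_n(\mu_0). \tag{6}$$

**Lemma 5.** *The function $j$ is smooth near $(0,0)$, and at $(0,0)$*
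$$j_{tt}+j_{\theta\theta}=2\int c\,\sum_{k=1}^n\big(\lambda_k^{-1}|\nabla f_k|^2-\rho_0f_k^2\big)\,d\sigma. \tag{7}$$

*Proof.* The distance $|Fx-Fy|$ is comparable to $|x-y|$, and every parameter derivative of $Fx-Fy$ is $O(|x-y|)$. So all parameter derivatives of $G(Fx,Fy)$ of positive order are bounded, and we may differentiate under the integral.

Write $\mathcal D$ for $\partial_t^2+\partial_\theta^2$ evaluated at $(0,0)$. Let $a$ be the vector field $\nabla_t\partial_tF+\nabla_\theta\partial_\theta F$ at $(0,0)$. The fields $\partial_tF=v$ and $\partial_\theta F=w$ are orthogonal and of equal length. Hence, for smooth $h$,
$$\mathcal D(h\circ F)=a\cdot\nabla h-|v|^2\Delta h .$$
Integrate this against $\mu_0$ and use $\int h\circ F\,d\mu_0=\int h\,(1-\Delta\varphi_t)\,d\sigma$. The result is
$$\int a\cdot\nabla h\,d\mu_0=-\int c\,\Delta h\,d\sigma. \tag{8}$$

On the Kähler manifold $S^2\times S^2$, the vector $(w(x),w(y))$ is $i$ times $(v(x),v(y))$. The sum of the Hessians of $G$ in these two directions therefore depends only on $\partial\bar\partial G$. In stereographic coordinates,
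$$G=-\log|z-z'|^2+\log(1+|z|^2)+\log(1+|z'|^2)-\log4,$$
and the first term is pluriharmonic off the diagonal. So for $x\neq y$,
$$\mathcal D\,G(Fx,Fy)=a(x)\cdot\nabla_xG+a(y)\cdot\nabla_yG+|v(x)|^2+|v(y)|^2 .$$

The last two terms contribute nothing to $\mathcal Dj$, because $\int f_k\,d\mu_0=0$. The gradient of $G$ is integrable, and $\int G(\cdot,y)f_k(y)\,d\mu_0(y)=f_k/\lambda_k+\text{const}$. Using (8), we get
$$\mathcal Dj=\sum_k\lambda_k^{-1}\int a\cdot\nabla(f_k^2)\,d\mu_0=-\sum_k\lambda_k^{-1}\int c\,\Delta(f_k^2)\,d\sigma .$$
Finally, $\Delta(f_k^2)=2\lambda_k\rho_0f_k^2-2|\nabla f_k|^2$. ∎

We use the following existence theorem.

**Theorem** (Chen [C]; in this form, Chen–He [CH, Theorem 3.1]). *Let $\varphi_0,\varphi_1$ be smooth with $1-\Delta\varphi_0>0$ and $1-\Delta\varphi_1>0$. For each $0<\varepsilon\le1$ they are joined by a smooth path $(\varphi_t)_{0\le t\le1}$ with*
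$$\rho_t=1-\Delta\varphi_t>0,\qquad \rho_t\ddot\varphi_t-|\nabla\dot\varphi_t|^2=\varepsilon. \tag{9}$$
*The $C^1$ norm of $\varphi$ on $S^2\times[0,1]$ and $\sup\rho_t$ are bounded by a constant $M$ independent of $\varepsilon$.*

These paths are called *$\varepsilon$-geodesics*. The *weak Mabuchi geodesic* is their uniform limit as $\varepsilon\to0$.

**Proposition 6.** *There is a constant $A=A(n,M)$ such that $J_n(\mu_t)+A\varepsilon t^2$ is convex along each of these $\varepsilon$-geodesics.*

*Proof.* Fix an $n$-dimensional subspace of $\mathcal H$ spanned by spherical harmonics. The form $\operatorname{Var}_{\rho\sigma}$ is positive definite on it for every probability density $0\le\rho\le M$. These densities form a weak-$*$ compact set, so the positivity is uniform. Thus $\lambda_n(\rho\sigma)\le B$ for some $B=B(n,M)$.

Let $f$ be one of the first $n$ normalized nonconstant eigenfunctions, and put $\bar f=\int f\,d\sigma$. Since $\int f\rho\,d\sigma=0$, we have
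$$\bar f^{\,2}\le\int(f-\bar f)^2\rho\,d\sigma\le M\int(f-\bar f)^2d\sigma.$$
Also $\int(f-\bar f)^2d\sigma\le D(f)/2\le B/2$. Hence
$$\sum_{k\le n}\int f_k^2\,d\sigma\le A:=n(1+M)B/2 .$$

Now apply Lemma 5 at any interior time. By (9), $c=\varepsilon/\rho>0$. By (6), $j_{\theta\theta}\le0$. So (7) gives $j_{tt}\ge-2A\varepsilon$.

By (6) again, at every interior time the continuous function $J_n(\mu_t)+A\varepsilon t^2$ is touched from below by a smooth function whose second derivative there is nonnegative. Such a function is convex. Indeed, after adding $\delta t^2$ with $\delta>0$ and subtracting any affine function, it has no interior maximum. ∎

**Proof of Theorem 2.** As $\varepsilon\to0$, the densities $\rho_t$ stay bounded and converge weak-$*$. Since $H^1\subset L^2$ is compact, the operators $C_{\mu_t}$ converge in norm. Pass to the limit in Proposition 6. ∎

## 4. The inequality in Theorem 1

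First let $n=n_l:=l(l+2)$, the dimension of $V=H_1\oplus\dots\oplus H_l$. Take the functions $Y_{rj}/\sqrt{\Lambda_r}$, $1\le r\le l$, as trial functions in (2). The sum of their squares is the constant $S_n$, so
$$J_n(\mu)\ge S_n-E(\mu). \tag{10}$$

Let $\mu=(1-\Delta\varphi_1)\sigma$ be smooth and positive. Join $\varphi_0=0$ to $\varphi_1$ by an $\varepsilon$-geodesic. Then $E(\mu_t)=D(\varphi_t)=O(t^2)$. By (10), the convex function $J_n(\mu_t)+A\varepsilon t^2$ has nonnegative right derivative at $t=0$. Hence $J_n(\mu)+A\varepsilon\ge S_n$. Let $\varepsilon\to0$, and then use (4) to reach all admissible $\mu$.

For general $n$, write $n=(1-\vartheta)n_{l-1}+\vartheta n_l$ with $0<\vartheta\le1$, where $n_0=0$ and $J_0=0$. The sequence $J_n(\mu)$ is concave in $n$, while $S_n$ is affine on $[n_{l-1},n_l]$. Therefore
$$J_n(\mu)\ge(1-\vartheta)J_{n_{l-1}}(\mu)+\vartheta J_{n_l}(\mu)\ge S_n .$$
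This proves the inequality. It also shows that equality at $n$ forces equality at $n_l$.

## 5. The equality case

Round measures give equality by Möbius invariance. For the converse we may assume $n=n_l$.

We will use one algebraic fact. A homogeneous polynomial of degree $d$ on $\mathbb R^3$, restricted to $S^2$, has a nonzero component in $H_d$ exactly when it is not divisible by $|x|^2$. Note that $|x|^2$ is irreducible over $\mathbb C$.

**Lemma 7.** *There is a weak neighbourhood of $\sigma$, in the space of all probability measures, in which every $\mu$ with $J_n(\mu)\le S_n$ is round.*

*Proof.* **Step 1: the Hessian at $\sigma$.** Since $\lambda_n^0<\lambda^0_{n+1}$, the functional $J_n$ is smooth on densities uniformly close to $1$. By Section 4 it is critical at $1$. For $a\in W:=H_2\oplus\dots\oplus H_l$ (with $W=0$ if $l=1$), write
$$J_n((1+a)\sigma)=S_n+Q(a)+O(|a|^3).$$
We claim that the quadratic form $Q$ is positive definite. By Schur's lemma, $Q$ is diagonal with respect to the spaces $H_L$ and scalar on each of them.

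Let $\psi\in H_L$ with $2\le L\le l$. Apply Lemma 5 to $\varphi_t=t\psi+\frac12t^2|\nabla\psi|^2$, for which $c=0$. Together with (6), it gives
$$2\Lambda_L^2Q(\psi)\ge j_{tt}=-j_{\theta\theta}.$$
Let $P$ be the $L^2(\sigma)$-projection onto $V$. The functions $f_k\circ\beta_{-\theta}$ are orthonormal with mean zero. Expanding them in spherical harmonics gives
$$j(0,\theta)\le S_n-(\Lambda_l^{-1}-\Lambda_{l+1}^{-1})\sum_k\|(1-P)(f_k\circ\beta_{-\theta})\|^2_{L^2(\sigma)} .$$
So $Q(\psi)>0$ unless $w\cdot\nabla$ maps $V$ into $V$. Up to sign, $w\cdot\nabla f$ is the Poisson bracket $\{\psi,f\}=x\cdot(\nabla\psi\times\nabla f)$.

If $Q$ were not positive on $H_L$, we would therefore have $\{H_L,H_l\}\subset V$, and the same after complexification. But
$$\{(x_1+ix_2)^L,(x_1+ix_3)^l\}=-Ll\,(x_1+ix_2)^{L-1}(x_1+ix_3)^{l-1}(x_1+ix_2+ix_3).$$
This product of linear forms has a nonzero component of degree $L+l-1>l$. The claim follows.

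**Step 2: centering.** Let $\gamma_p$, $|p|<1$, be the Möbius maps of Hersch's centering argument, with $\gamma_0=\mathrm{id}$. The map $p\mapsto\int\gamma_p\,d\sigma\in\mathbb R^3$ vanishes at $0$ and is a local diffeomorphism there. As $\mu\to\sigma$ weakly, the maps $p\mapsto\int\gamma_p\,d\mu$ converge to it locally uniformly. By degree theory they have zeros tending to $0$. We may thus assume $\int x\,d\mu=0$, with $\mu$ still weakly close to $\sigma$.

**Step 3: the moments of degree at most $l$ vanish.** Let $a\in W$ and $b\in H_{l+1}\oplus\dots\oplus H_{4l}$ be the components of $\mu$ in these spaces. Both are small.

To first order in $a$, the top $n$-dimensional spectral subspace of $C_{(1+a)\sigma}$ is the graph $V_a$ of a linear map
$$X(a):V\to H_{l+1}\oplus\dots\oplus H_{2l}.$$
This map depends linearly and rotation-equivariantly on $a$. Let $u_k$ be a $D$-orthonormal basis of $V_a$. Since the $u_k$ have degree at most $2l$,
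$$T(a,b)=\sum_k\int u_k^2\,d\mu-\sum_k\Big(\int u_k\,d\mu\Big)^2$$
is a smooth rotation-invariant function of $(a,b)$ alone. By (2), $J_n(\mu)\ge T(a,b)$. The function $T$ has three properties.

* $T(0,b)=S_n$.
* $T(a,0)=S_n+Q(a)+O(|a|^3)$. Indeed, $V_a$ is within $O(|a|^2)$ of the spectral subspace, where the trace is stationary.
* $\partial_aT(0,b)=0$. The second sum in $T$ is $O(|a|^2)$, and the first is affine in $b$. So $\partial_aT(0,b)$ consists of an invariant linear form on $W$ and an invariant pairing of $W$ with $H_{l+1}\oplus\dots\oplus H_{4l}$. Both vanish by Schur's lemma.

Consequently
$$J_n(\mu)\ge S_n+Q(a)-O\big(|a|^2(|a|+|b|)\big).$$
In a small enough neighbourhood, $J_n(\mu)\le S_n$ therefore forces $a=0$.

**Step 4: conclusion.** Now $V$ attains the supremum in (2). Vary $f\in V$ in the direction of a harmonic $Y$ of degree greater than $l$. The first variation gives $\int fY\,d\mu=0$. So $f\mu$ has a density in $H_0\oplus V$ for every $f\in V$.

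In particular, $\mu=\sum_ix_i\,(x_i\mu)$ has a polynomial density $\rho$. Let $d$ be its top harmonic degree. Then $(x_1+ix_2)^l\rho$ has a nonzero component of degree $l+d$. Hence $d=0$ and $\mu=\sigma$. ∎

**End of the proof of Theorem 1.** Let $\mu$ be admissible with $J_n(\mu)=S_n$. Choose smooth approximations $\mu^i\to\mu$ as in (4). Join $\sigma$ to $\mu^i$ by an $\varepsilon_i$-geodesic $\Gamma_i$, where $\varepsilon_i\to0$ so fast that $A_i\varepsilon_i\to0$. By Proposition 6, $J_n\le S_n+o(1)$ on $\Gamma_i$.

By (9), $\ddot\varphi>0$ and
$$\frac{d^2}{dt^2}D(\varphi_t)=2\int\big(|\nabla\dot\varphi|^2+(1-\rho)\ddot\varphi\big)d\sigma=2\int\ddot\varphi\,d\sigma-2\varepsilon_i\ge-2\varepsilon_i .$$
So $E\le E(\mu)+\varepsilon_i$ on $\Gamma_i$.

The probability measures on $S^2$ form a compact metrizable space in the weak topology. A subsequence of the paths $\Gamma_i$ therefore converges in the Hausdorff sense to a compact connected set $\Gamma$ containing $\sigma$ and $\mu$. By lower semicontinuity, $J_n\le S_n$ and $E<\infty$ on $\Gamma$. In particular, $\Gamma$ contains no Dirac mass.

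A weak limit of round measures is either round or a Dirac mass. So the round measures form a closed subset of $\Gamma$. By Lemma 7 and Möbius invariance, they also form an open subset. Since $\Gamma$ is connected, $\mu$ is round. ∎

## 6. Consequences of Theorem 1

**Proof of Corollary 3.** Put $\delta_k=J_k(\mu)-S_k\ge0$. Let $d_k$ be the right derivative of $\Phi$ at $1/\lambda_k^0$; the sequence $d_k$ is nonnegative and nonincreasing. Convexity and summation by parts give
$$\sum_{k\le n}\big(\Phi(1/\lambda_k)-\Phi(1/\lambda_k^0)\big)\ge\sum_{k<n}(d_k-d_{k+1})\delta_k+d_n\delta_n\ge0. \tag{11}$$
This proves (a).

For $n\ge4$ the middle expression is at least $(d_3-d_4)\delta_3$. So the inequality for $n=\infty$ is strict whenever $\mu$ is not round, $\Phi$ is strictly convex on $[\frac16,\frac12]$, and the round series converges. Taking $\Phi(x)=x^s$ proves (b).

For (c), fix $t\ge5/4$ and let $h(x)=e^{-t/x}$. This function is convex on $[0,t/2]$ and concave afterwards. Define $\Phi=h$ on $[0,\frac12]$, and continue $\Phi$ by the tangent line $e^{-2t}(1+4t(x-\frac12))$. Then $\Phi$ is convex. Put $b=\frac12+\frac{2.05}{4t}$. We have
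$$Z_\sigma(t)-1\le e^{-2t}\big(3+5e^{-5}+7e^{-25/2}+\cdots\big)<3.05\,e^{-2t}=\Phi(b).$$
Moreover $h(b)>\Phi(b)$, because
$$2t-\frac tb=\frac{2.05}{1+1.025/t}\ge\frac{2.05}{1.82}>1.12>\log3.05 .$$

If $1/\lambda_1\ge b$, then $Z_\mu(t)-1\ge h(b)>Z_\sigma(t)-1$.

Otherwise all the numbers $1/\lambda_k$ lie in $[0,b]$. On $[\frac12,b]$ the function $h-\Phi$ starts with zero value and slope, is convex and then concave, and ends positive. Thus $h\ge\Phi$ on $[0,b]$, and the strict form of (a) finishes the proof. ∎

Theorem 1 also transfers to other surfaces.

**Corollary 8.** *(a) Let $\Sigma$ be a closed oriented Riemannian surface with a holomorphic map $\Sigma\to S^2$ of degree $d\ge1$. Then for all $n$,*
$$\sum_{k\le n}\lambda_k(\Sigma)^{-1}\ge\frac{\operatorname{Area}\Sigma}{4\pi d}\,S_n .$$

*(b) Let $\Omega$ be a compact Riemannian surface of genus zero with smooth boundary of length $L$. Its nonzero Steklov eigenvalues $p_k$ satisfy*
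$$\sum_{k\le n}p_k^{-1}\ge\frac{L}{4\pi}\,S_n,$$
*and the constant is optimal for every $n$.*

*Proof.* (a) The push-forward $\mu$ of the normalized area has a density in $L^p$ for some $p>1$. Pulling back a function multiplies its Dirichlet integral by $d$. By min–max, $\lambda_k(\Sigma)\operatorname{Area}\Sigma\le4\pi d\,\lambda_k(\mu)$. Apply Theorem 1.

(b) Embed $\Omega$ conformally in $S^2$, and let $\mu$ be the normalized boundary length. It is admissible by the compact trace theorem. Restricting functions to $\Omega$ gives $p_kL\le4\pi\lambda_k(\mu)$, and Theorem 1 applies. For optimality, Girouard and Lagacé [GL] construct domains in the round sphere along which $p_kL\to4\pi\lambda_k^0$ for every $k$. ∎

For $n=3$, part (a) is the inequality of Yang and Yau [YY].

## 7. Proof of Theorem 4

Write $C_\rho$ and $E(\rho)$ for $C_{\rho\sigma}$ and $E(\rho\sigma)$. Let $\ell(x)=x-\log(1+x)$. For probability densities $\rho\in L^p$ define
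$$K(\rho)=\int\rho\log\rho\,d\sigma-E(\rho),\qquad \mathcal L_m(\rho)=mK(\rho)-\operatorname{Tr}\ell(mC_\rho)+\operatorname{Tr}\ell(mC_1).$$
The Green kernel has only a logarithmic singularity, so $\rho\mapsto C_\rho$ is continuous from $L^p$ to the Hilbert–Schmidt class. Hence $\mathcal L_m$ is continuous in $L^p$.

Morpurgo's formula [M1] states that $\eta(1)=K(\rho)$ for smooth positive $\rho$. In particular $K$ and $\mathcal L_m$ are Möbius invariant as functions of the measure $\rho\sigma$, first for smooth densities and then in general by continuity.

**Lemma 9.** *If $\rho\in L^p$ satisfies (1), then $\eta(1)\ge K(\rho)$.*

*Proof.* By (3), for $s>1$,
$$\operatorname{Tr}\tilde C_\rho^s-\operatorname{Tr}C_\rho^s=s\int_0^1D\big((C_\rho+\theta\,\varphi\otimes\varphi)^{s-1}\varphi,\varphi\big)\,d\theta .$$
For $\theta>0$, the vector $\varphi$ is orthogonal to the kernel of $C_\rho+\theta\,\varphi\otimes\varphi$. So the right side tends to $E(\rho)$ as $s\downarrow1$, and
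$$\operatorname{Tr}\tilde C_\rho^s-\zeta_\sigma(s)\to\eta(1)+E(\rho).$$
For $\rho^\tau=e^{-\tau\Delta}\rho$, the corresponding limit is $\int\rho^\tau\log\rho^\tau d\sigma$, by Morpurgo's formula.

The operator $\tilde C_{\rho^\tau}$ is an average of unitary conjugates of $\tilde C_\rho$. Thus $\operatorname{Tr}\tilde C_{\rho^\tau}^s\le\operatorname{Tr}\tilde C_\rho^s$. Let $s\downarrow1$, and then $\tau\to0$. ∎

**Lemma 10.** *For every probability density $\rho\in L^p$ and every $m>0$, we have $\mathcal L_m(\rho)\ge0$.*

*Proof.* By continuity we may assume $M^{-1}\le\rho\le M$ for some $M$.

**Step 1: a heat kernel formula.** We claim that
$$\mathcal L_m(\rho)=m\int\rho\log\rho\,d\sigma-\int_0^\infty\Big(\operatorname{Tr}e^{-\tau(\Delta+m\rho)}-\operatorname{Tr}e^{-\tau(\Delta+m)}\Big)\frac{d\tau}\tau. \tag{12}$$
Let $B_\rho^l$ be the compression of $\Delta+m\rho$ to $H_0\oplus\dots\oplus H_l$. Let $C_\rho^l$ be the compression of $C_\rho$ to $H_1\oplus\dots\oplus H_l$. Taking the Schur complement of the constants and using Frullani's integral gives
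$$\log\frac{\det(1+mC^l_\rho)}{\det(1+mC^l_1)}=\log\frac{\det B^l_\rho}{\det B^l_1}=-\int_0^\infty\big(\operatorname{Tr}e^{-\tau B^l_\rho}-\operatorname{Tr}e^{-\tau B^l_1}\big)\frac{d\tau}\tau .$$

The computation behind (10) shows that $\operatorname{Tr}C^l_\rho-\operatorname{Tr}C^l_1\to-E(\rho)$ as $l\to\infty$. So the left side tends to $\mathcal L_m(\rho)-m\int\rho\log\rho\,d\sigma$.

On the right, the term of first order in $\rho-1$ vanishes, because $\sum_jY_{rj}^2$ is constant. Duhamel's formula then bounds the difference of traces, uniformly in $l$, by
$$\tfrac12\tau^2m^2\|\rho-1\|_\infty^2\,e^{-\tau m/M}Z_\sigma(\tau).$$
Dominated convergence proves (12).

**Step 2: polarization decreases $\mathcal L_m$.** Let $U$ be a spherical cap and $\iota$ the inversion in its boundary circle. The *polarization* of $\mu$ is the measure equal to $\max(\mu,\iota_*\mu)$ on $U$ and to $\min(\mu,\iota_*\mu)$ off $U$.

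By Möbius invariance we may assume that $U$ is a hemisphere. Then $\iota$ is an isometry, so polarization preserves $\int\rho\log\rho\,d\sigma$. By Trotter's formula, $\operatorname{Tr}e^{-\tau(\Delta+m\rho)}$ is the limit as $N\to\infty$ of
$$\int\prod_{j\in\mathbb Z/N}p_{\tau/N}(x_j,x_{j+1})\,e^{-\tau m\rho(x_j)/N}\,d\sigma(x_j),$$
where $p_t$ is the round heat kernel.

Write each integration variable as $x_j^{e_j}$ with $e_j=\pm1$, where $x_j^+\in U$ and $x_j^-=\iota x_j^+$. The round heat kernel decreases with distance. So the two kinds of factors take the forms
$$a_j+b_je_je_{j+1}\qquad\text{and}\qquad c_j-d_je_j,\qquad\text{with }a_j,b_j,c_j\ge0 .$$
After the substitution $e\to-e$, the sum of the product over all signs is visibly a polynomial in the $d_j$ with nonnegative coefficients. Polarization replaces each $d_j$ by $|d_j|$. It therefore does not decrease the trace, and by (12) it does not increase $\mathcal L_m$.

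**Step 3: competing symmetries.** In the stereographic plane, $\mu$ has Lebesgue density $r=\rho r_0$, where $r_0=\pi^{-1}(1+|z|^2)^{-2}$. Half-planes are spherical caps.

The symmetric decreasing rearrangement $r^*$ is an $L^1$ limit of iterated polarizations of $r$ in half-planes containing the origin [BS]. These polarizations preserve the bounds $M^{-1}r_0\le r\le Mr_0$. Under these bounds, $L^1$ convergence of $r$ implies $L^p$ convergence of $\rho$. By Step 2, replacing $r$ by $r^*$ does not increase $\mathcal L_m$.

Now apply the Carlen–Loss theorem ([CL]; [LL, Theorem 4.6]) to $\sqrt r\in L^2(\mathbb R^2)$. It says that alternating this rearrangement with a fixed quarter turn of the sphere produces a sequence converging to $r_0$ in $L^1$. Both operations preserve the bounds, and neither increases $\mathcal L_m$. Hence $\mathcal L_m(\rho)\ge\mathcal L_m(1)=0$. ∎

**Proof of Theorem 4.** For $\lambda>0$ we have $\int_0^\infty(1-e^{-mt}-mt)e^{-t\lambda}\,dt/t=-\ell(m/\lambda)$. Summing over both spectra gives
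$$R(m)=m\,\eta(1)-\operatorname{Tr}\ell(mC_\rho)+\operatorname{Tr}\ell(mC_1).$$
By Lemmas 9 and 10, $R(m)\ge\mathcal L_m(\rho)\ge0$.

The function $\ell$ is strictly convex and $\mu$ is not round. So the strict form of Corollary 3(a) gives $R(m)<m\,\eta(1)$. In particular $\eta(1)>0$. Since $R(m)/m\to\eta(1)$ as $m\to0$, we also have $R(m)>0$ for small $m$.

For $0<s<1$, insert
$$t^s=\frac s{\Gamma(1-s)}\int_0^\infty(1-e^{-mt})\,m^{-s-1}dm$$
into the definition of $\eta$. By (1), Fubini's theorem applies, and
$$\eta(s)=\frac{s\sin\pi s}\pi\int_0^\infty R(m)\,m^{-s-1}\,dm>0 .$$
The range $s>1$ is Corollary 3(b). ∎
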